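# The Power of Portals: Multicommodity Buy-at-Bulk Below the Logarithmic Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniform multicommodity buy-at-bulk network design. We are given an undirected graph and $k$ demands, and sending $y$ units through an edge costs its length times $f(y)$, where $f$ is concave. The best known approximation ratio is $O(\log k)$, obtained by embedding the graph into a random tree.

We give a polynomial time $O(\log k/\log\log k)$-approximation. The algorithm never reads $f$, so one routing achieves this ratio for all concave functions at once. For such a simultaneous guarantee the ratio is optimal. In planar graphs, minor-free graphs and doubling metrics we obtain a constant ratio, again for all concave functions at once. In general graphs we obtain a constant ratio for $f(y)=y^p$ with any fixed $p<1$, and for every function whose economies of scale are at least as strong.

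The main building blocks are nested colored layers, edge replacements and portals, the last of which we adapt from dynamic algorithms for the Steiner tree.

## 1 Introduction

Consider a carrier that has to connect many pairs of cities and gets a volume discount on every link. It would like to keep each route short, and it would also like many routes to share the same links. Formally, we are given an undirected graph $G=(V,E,c)$ with positive edge lengths and $k$ demands $(s_q,t_q,w_q)$. We have to choose an $s_q$–$t_q$ path for every demand. If $x_e$ is the total weight of the demands that use $e$, we pay $\sum_e c_e f(x_e)$, where $f$ is concave and nondecreasing and $f(0)=0$. Linear $f$ gives shortest paths, and $f(y)=1$ for $y>0$ gives the Steiner forest problem.

This is the *uniform multicommodity buy-at-bulk* problem of Awerbuch and Azar [AA97]. They reduced it to embedding a metric into a random tree. With the optimal embeddings of [FRT04], in their version for terminals [GNR10], this gives ratio $O(\log k)$. To our knowledge this bound has not been improved since, even for planar graphs or for $f(y)=\sqrt y$. On the other side, Andrews [And04] ruled out ratio $O(\log^{1/4-\varepsilon}|V|)$ unless NP has randomized quasi-polynomial time algorithms.

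The tree embedding is our point of reference. Its distortion is logarithmic already for grids, so a better ratio needs a different host for the flow.

Our host resembles the one in the dynamic Steiner tree algorithms of Łącki, Oćwieja, Pilipczuk, Sankowski and Zych [ŁOP+15]. They keep a network in nested layers, treat the components of each layer as colors, and control its weight by edge replacements. All access to the metric goes through a few *portals* per vertex, and a sparse *emulator* built on the portals takes the place of the metric closure. Their goal was fast updates. We adapt their use of portals, and show that emulators give better approximations for a static problem. The reason is that an emulator can trade its size against its stretch, which a tree cannot do.

### 1.1 Our results

Call $f$ *$p$-economical* if $f(\beta y)\le \beta^p f(y)$ for all $\beta\ge1$ and all $y\ge w_{\min}$, where $w_{\min}$ is the smallest demand weight. The function $y^p$ is an example. Our results are listed in Table 1.

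| Graphs | Cost functions | Previous ratio | Our ratio |
|---|---|---|---|
| general | all concave | $O(\log k)$ | $O(\log k/\log\log k)$ |
| general | $p$-economical, $p<1$ | $O(\log k)$ | $O((1-p)^{-4})$ |
| excluding a fixed minor | all concave | $O(\log k)$ | $O(1)$ |
| fixed doubling dimension | all concave | $O(\log k)$ | $O(1)$ |

*Table 1. The previous ratios hold in expectation for each single function. In each row we compute, in polynomial time, one routing that achieves our ratio for all listed functions at once.*

**Simultaneous approximation.** The first row is tight as a simultaneous guarantee. There are instances in which every routing is a factor $\Omega(\log k/\log\log k)$ from optimal for some concave function. Thus we determine the best simultaneous ratio up to a constant factor. For a single given $f$, a gap to the hardness bound of [And04] remains.

**A reduction to one scale.** All rows follow from one generic theorem (Theorem 7.1). It reduces buy-at-bulk, at a constant loss, to a question that involves neither demands nor $f$: given a set $A$ and a radius $r$, connect all pairs of $A$ within distance $r$ by short walks in a short network.

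**Logarithmic costs.** For unit demands, $\ln(1+y)$ is $3/4$-economical. The second row therefore gives a constant-factor approximation for minimizing Rosenthal's potential in undirected fair cost-sharing games. Minimizers of this potential are used to bound the price of stability [RGR26].

### 1.2 Related results

**Buy-at-bulk.** Constant ratios are known when all demands share a sink [GMM09, GKPR07]. They are also known for the rent-or-buy functions $\min(y,M)$ [KGR02, GKPR07], which we use as a subroutine. For a single cable type, Mansour and Peleg [MP94] route on a light spanner. With the spanners of Chechik and Wulff-Nilsen [CW16], their approach gives $O(\log k/\log\log k)$ in that special case. When every edge has its own cost function, polylogarithmic ratios are known [CHKS10].

**Unknown cost functions.** For a single sink, Goel and Estrin [GE05] gave a simultaneous logarithmic approximation, and Goel and Post [GP12] improved it to a constant. The latter is the closest predecessor of our work, and we follow it in building layers from rent-or-buy solutions. For many commodities, Gupta, Hajiaghayi and Räcke [GHR06] achieve $O(\log^2|V|)$ with routes that are oblivious to the demands as well.

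**Clustering and spanners.** Lemma 4.2 is the prize-collecting clustering of Bateni, Hajiaghayi and Marx [BHM11] in the form that we need. Lemma 5.2 is a reduction from lightness to sparsity, in the spirit of [CW16, BLW19, LS23]. We prove it by edge replacements, which go back to Imase and Waxman [IW91]. Lemma 6.4 uses portals as in [TZ05, ŁOP+15], with growing density thresholds as in [EP04]. We include proofs of all three.

### 1.3 Organization of the paper

Section 2 fixes notation and Section 3 sketches the algorithm. Section 4 builds the layers and splits the demands among them. Section 5 reduces a layer to single scales, and Section 6 constructs emulators for one scale. Section 7 combines these parts and proves the lower bound. Section 8 lists open questions.

## 2 Preliminaries

We assume that $G$ is connected, $s_q\ne t_q$ and $w_q>0$. We write $d$ for the distance in $G$ and $c(F)$ for the length of an edge set $F$. A *cost function* is a concave nondecreasing function $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$ that is not identically zero. We identify a routing with its load vector $x$. We put $\mathrm{cost}_f(x)=\sum_e c_ef(x_e)$ and denote its minimum by $\mathrm{OPT}_f$.

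The problem is sometimes stated for nondecreasing subadditive $f$, such as the price of the cheapest bundle of cables. For $y>0$, the concave function $\inf_{z>0} f(z)(1+y/z)$ then lies between $f(y)$ and $2f(y)$. So our bounds for all concave functions extend to this version.

A *network* is a multigraph on a subset of $V$ in which an edge $uv$ has length $d(u,v)$ and stands for a fixed shortest path of $G$. We write $\ell(N)$ for the total length of a network $N$ and $d_N$ for its distances.

**Rent-or-buy.** For $F\subseteq E$, let $d^F(s,t)$ be the minimum of $c(P\setminus F)$ over all $s$–$t$ paths $P$. For $b,\rho>0$ define
$$\mathrm{rent}(F)=\sum_q w_q\,d^F(s_q,t_q),\qquad \mathrm{RB}(b,\rho)=\min_{F\subseteq E}\ \big(b\,c(F)+\rho\,\mathrm{rent}(F)\big).$$
Taking $F=\{e: b\le\rho x_e\}$ shows that every routing $x$ satisfies
$$\mathrm{RB}(b,\rho)\le\sum_e c_e\min(b,\rho x_e).\tag{1}$$

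**Theorem 2.1** ([KGR02]; see also [GKPR07]). *There are a constant $C_0\ge1$ and a polynomial time algorithm that, given $M>0$, finds $F$ with $M c(F)+\mathrm{rent}(F)\le C_0\,\mathrm{RB}(M,1)$.*

We also use the 2-approximation for Steiner forest [AKR95, GW95] and the following standard fact.

**Lemma 2.2.** *For every cost function $f$ and finite set $Y\subset(0,\infty)$ there are coefficients $a_M\ge0$ with $f(y)=\sum_{M\in Y}a_M\min(y,M)$ for all $y\in Y\cup\{0\}$.*

*Proof.* Let $0=y_0<y_1<\dots<y_h$ list $Y\cup\{0\}$. Let $\mu_i$ be the slope of the chord of $f$ over $[y_{i-1},y_i]$, and let $\mu_{h+1}=0$. The slopes are nonincreasing, so we can take $a_{y_i}=\mu_i-\mu_{i+1}$. ∎

## 3 Overview of our algorithm

By Lemma 2.2 it is enough to compete with all rent-or-buy optima at once. We select rent-or-buy solutions whose lengths $W_j$ fall geometrically and whose rents $R_j$ rise geometrically. These are the *layers*.

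With a single sink, every demand climbs from layer to layer towards the sink. With many commodities a layer has many components, which we call *colors*. A demand may pass through many colors of one layer, and through unrelated colors in different layers. We remove both obstacles by *closing* each layer, at a constant factor in length. Afterwards a demand needs only one color per layer, and its colors are nested.

The demand then climbs through these colors, crosses inside the last one, and descends. Its entry points are chosen by their true distances from its terminals. The stretch incurred in one layer therefore does not carry over to the next.

It remains to serve the hops inside one layer, whose lengths span many scales. We process the scales in increasing order. If many hops of a scale are badly served, edge replacements shorten an auxiliary tree by a proportional amount. The initial length of that tree thus pays for all scales together. What is left is one small instance per scale, and we solve it with an emulator.

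The size of the emulator multiplies only the buying cost, and its stretch multiplies only the rent. The two losses therefore add. In general graphs we take size $O(\sqrt{\log k})$ per vertex and stretch $O(\log k/\log\log k)$.

## 4 Layers and colors

### 4.1 Choosing the layers

**Lemma 4.1.** *In polynomial time we can find edge sets $F_0,\dots,F_m$ and numbers $W_j\ge c(F_j)$ and $R_j\ge\mathrm{rent}(F_j)$ such that:*

1. *$R_0=0$ and $W_m=0$;*
2. *$W_{j+1}\le W_j/8$ and $R_{j+1}\ge 2R_j$ for all $j<m$;*
3. *$\min_j\,(bW_j+\rho R_j)\le 16C_0\,\mathrm{RB}(b,\rho)$ for all $b,\rho>0$.*

*Proof.* Let $w_{\rm tot}=\sum_q w_q$. As candidates we take the empty set, a 2-approximate Steiner forest, and the outputs of Theorem 2.1 for $M=2^iw_{\min}$, where $0\le i\le\lceil\log_2(w_{\rm tot}/w_{\min})\rceil$. We claim that for every $M>0$ some candidate is within a factor $2C_0$ of $\mathrm{RB}(M,1)$.

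If $M\le w_{\min}$, then $\mathrm{RB}(M,1)$ is at least $M$ times the Steiner forest optimum. Indeed, the bought edges together with the rented paths connect all demands. If $M\ge w_{\rm tot}$, the empty set is optimal, because $d(s,t)\le d^F(s,t)+c(F)$ for every $F$. Otherwise we use a threshold in $[M,2M]$. This proves the claim, and it extends to all $b,\rho$ since $\mathrm{RB}(b,\rho)=\rho\,\mathrm{RB}(b/\rho,1)$.

For each candidate, round its length up to a power of 8 and its rent up to a power of 2, leaving zeros unchanged. Keep one candidate for each resulting pair $(W,R)$ that is minimal in the coordinatewise order, and sort by decreasing $W$. Both coordinates are now strictly monotone, which gives property 2. The Steiner forest and the empty set give property 1. Rounding loses a factor of at most 8, which gives property 3. ∎

### 4.2 Closing a layer

The *colors* of an edge set $Z$ are the connected components of $(V,Z)$. For subgraphs $L$ and $Y$, we write $c(L\setminus Y)$ for the length of the edges of $L$ that are not in $Y$.

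**Lemma 4.2.** *Given $F\subseteq E$, we can compute in polynomial time a set $Z\supseteq F$ with $c(Z)\le3c(F)$ and the following property. For every connected subgraph $L$ of $G$ there is a color $Y$ of $Z$ with $c(L\setminus Y)\le 2c(L\setminus F)$.*

We call $Z$ the *closure* of $F$.

*Proof.* Contract each component of $(V,F)$ to a node. Give the node a budget equal to the length of the edges of $F$ in that component. The budgets sum to $c(F)$.

We grow a forest $Z'$ on the nodes, starting with no edges. Its components are called clusters. A cluster is *active* if one of its nodes has budget left. All active clusters $S$ raise their variables $y_S$ at unit rate, and each charges the increase to one of its nodes that has budget left. Suppose that an edge $e$ between two clusters reaches $\sum_{S:\,e\text{ leaves }S}y_S=c_e$. Then we add $e$ to $Z'$ and merge the two clusters. We stop when all budgets are used up.

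The clusters that ever occur form a laminar family. Call such a cluster *spent* if it had no budget left when it was merged, or if it survives to the end. While some spent cluster is left by exactly one edge of $Z'$, delete that edge. Finally let $Z=F\cup Z'$.

*Length.* We have $c(Z')=\sum_S y_S\deg(S)$, where $\deg(S)$ counts the edges of the final $Z'$ that leave $S$. At any moment of the growth, these edges form a forest on the current clusters. An inactive cluster is spent, so its degree is not 1. Hence the average degree of the active clusters is at most 2. This gives $c(Z')\le2\sum_Sy_S=2c(F)$.

*The property.* Let $X$ be the set of nodes that meet $L$. Let $Q\subsete X$ consist of the nodes that were charged only by clusters not containing all of $X$. Since $L$ is connected, an edge of $L\setminus F$ leaves each such cluster. The budgets in $Q$ therefore sum to at most $c(L\setminus F)$.

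Let $u,v\in X\setminus Q$ be distinct. The node $u$ was charged by some cluster $S\supseteq X$. A cluster that contains $u$ but not all of $X$ is a proper subset of $S$. It was merged while $u$ still had budget, so it is not spent. The same holds for $v$.

Before the deletions, $Z'$ contains a $u$–$v$ path. Suppose that an edge of this path is deleted, and consider the first one. The spent cluster responsible for it is left exactly once by the path, so it contains exactly one of $u$ and $v$. We have just excluded this.

Thus all nodes of $X\setminus Q$ lie in one color $Y$. (If there are none, choose any color.) An edge of $L$ outside $Y$ either is not in $F$ or belongs to a node of $Q$. Each kind has total length at most $c(L\setminus F)$. ∎

### 4.3 Splitting the demands into hops

Put $U_m=Z_m=\emptyset$. For $j=m-1,\dots,0$ let $U_j=F_j\cup Z_{j+1}$, and let $Z_j$ be the closure of $U_j$. Note that $F_m=\emptyset$, so $F_j\subseteq U_j$ for all $j$. Moreover $U_{j+1}\subseteq Z_{j+1}\subseteq U_j\subseteq Z_j$. Since $3(1+5/8)\le5$, induction gives
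$$c(Z_j)\le5W_j.\tag{2}$$

**Lemma 4.3.** *For every demand $q$ we can compute a sequence of vertices from $s_q$ to $t_q$, and assign each consecutive pair (a hop) to a layer $j<m$, so that:*

1. *both ends of a hop of layer $j$ lie in the same color of $Z_j$;*
2. *every demand has at most two hops in each layer;*
3. *the sum of $w_q\,d(u,v)$ over all demands $q$ and all their hops $uv$ of layer $j$ is at most $11R_{j+1}$.*

*Proof.* Fix a demand $(s,t,w)$. Let $\Delta=d(s,t)$, let $r_j=d^{U_j}(s,t)$, and let $P_j$ be a path attaining $r_j$. Then $0=r_0\le r_1\le\dots\le r_m=\Delta$. Let $J<m$ be the largest index with $r_J\le\Delta/9$.

For $j\le J$, Lemma 4.2 gives a color $Y_j$ of $Z_j$ with $c(P_j\setminus Y_j)\le2r_j$. We find it by trying all colors. Since $c(P_j)\ge\Delta$, we have
$$c(P_j\cap Y_j)\ge 7\Delta/9.\tag{3}$$
Let $a_j$ and $b_j$ be the first and the last vertex of $P_j$ in $Y_j$. The part of $P_j$ before $a_j$ and the part after $b_j$ use no edge of $Y_j$, so
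$$d(s,a_j)+d(b_j,t)\le2r_j.\tag{4}$$
In particular $a_0=s$ and $b_0=t$.

We claim that $Y_{j+1}\subseteq Y_j$ for $j<J$. Let $L$ be the union of $P_j$, the part of $P_{j+1}$ from $s$ to $a_{j+1}$, and $Y_{j+1}$. This graph is connected. All edges of $Y_{j+1}$ are in $U_j$, so
$$c(L\setminus U_j)\le r_j+2r_{j+1}\le\Delta/3.$$
By Lemma 4.2, some color $Y$ of $Z_j$ has $c(L\setminus Y)\le2\Delta/3$. By (3), both $P_j\cap Y_j$ and $Y_{j+1}$ are longer than $2\Delta/3$, so $Y$ shares an edge with each of them. The first fact gives $Y=Y_j$. The second gives $Y_{j+1}\subseteq Y$, because $Y_{j+1}$ is a connected subgraph of $Z_j$. This proves the claim.

We use the sequence $a_0,a_1,\dots,a_J,b_J,\dots,b_1,b_0$. For $j<J$, the hops $a_ja_{j+1}$ and $b_{j+1}b_j$ go to layer $j$. The hop $a_Jb_J$ goes to layer $J$. Hops with equal ends are dropped. Property 2 is immediate, and property 1 follows from the claim.

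By (4), the hops of a layer $j<J$ have total length at most $2r_j+2r_{j+1}\le4r_{j+1}$. The hop of layer $J$ has length at most $\Delta+2r_J\le11r_{J+1}$, by the choice of $J$. The weighted sum of $r_{j+1}$ over all demands is at most $\mathrm{rent}(F_{j+1})\le R_{j+1}$. This gives property 3. ∎

## 5 Skeletons via edge replacements

A *metric tree* is a finite tree whose edges are real segments, so that we may cut it at interior points of edges. We use metric trees only in the analysis. The next lemma says that many well separated shortcuts make a tree noticeably shorter, if we only ask it to stay near its old points.

**Lemma 5.1.** *Let $B$ be a metric tree, let $r>0$, and let $(x_a,y_a)$, $a\in A$, be pairs of points of $B$. Assume that $d_B(x_a,y_a)>24r$ for all $a$, and that $d_B(x_a,x_b)>24r$ for all $a\ne b$. By deleting parts of $B$ and joining some of the pairs $x_a,y_a$ by new segments of length $3r$, we can obtain a metric tree $B'$ with*
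$$\ell(B')\le\ell(B)-r|A|/6 .$$
*Moreover, every point of $B$ is within $d_B$-distance $12r$ of a point of $B$ that is kept.*

*Proof.* Assume $A\neq\emptyset$. Let $K_a$ be the closed ball of radius $12r$ around $x_a$ in $B$. These balls are disjoint. Draw an arc from $a$ to $b$ if $y_a\in K_b$. There are no loops and all out-degrees are at most one, so the resulting graph is 3-colorable. Hence there is $A'\subseteq A$ with $|A'|\ge|A|/3$ such that $y_a\notin K_b$ for all $a,b\in A'$.

Call a point $z$ *branching* if at least three components of $B\setminus\{z\}$ contain a point at distance more than $4r$ from $z$.

*Case 1: at least half of the balls $K_a$, $a\in A'$, contain a branching point.* Then there are at least $|A|/6$ branching points. Root $B$ arbitrarily, and let $B'$ consist of the points that have a descendant at distance at least $4r$. This is a subtree, and every point of $B$ is within $4r$ of it.

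Each branching point has at least two downward branches in $B'$. So $B'$ has at least $|A|/6$ lowest points. Below each of them we deleted a path of length $4r$, and these paths are disjoint.

*Case 2: at least half of these balls contain no branching point.* We go through the corresponding $a\in A'$ one by one and make one replacement for each. The replacement for $a$ deletes only points of $K_a$, and it attaches a segment at $x_a$ and $y_a$. By the choice of $A'$, when we reach $a$, the ball $K_a$ is intact, nothing new is attached to it, and $y_a$ is still present.

Consider the path from $x_a$ to $y_a$ in the current tree. Its first $12r$ units lie in $K_a$. Let $\sigma$ be its open subsegment at distances between $4r$ and $8r$ from $x_a$. For $z\in\sigma$, both directions along the path reach farther than $4r$ from $z$ in $B$. Since $z$ is not branching, every other component of $B\setminus\{z\}$ stays within $4r$ of $z$. Such a component lies in $K_a$, so it is unchanged in the current tree.

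Delete $\sigma$ together with all these side components. Two trees remain, one containing $x_a$ and the other containing $y_a$. Join them by the new segment. The length drops by at least $4r-3r=r$. All deleted points are within $12r$ of $x_a$, which is never deleted. We make at least $|A|/6$ such replacements. ∎

The *scale* of a pair of distinct vertices $u,v$ is the power of two $r$ with $r/2<d(u,v)\le r$.

**Lemma 5.2.** *Let the network $T$ be a tree, and let $\mathcal H$ be a set of pairs of distinct vertices of $T$. In polynomial time we can compute a network $N\supseteq T$, called the skeleton, and for each scale $r$ a set $A_r$ of endpoints of pairs in $\mathcal H$, such that:*

1. *$\sum_r r|A_r|\le24\,\ell(T)$ and $\ell(N)\le25\,\ell(T)$;*
2. *for every $uv\in\mathcal H$ of scale $r$, either $d_N(u,v)\le26r$, or both $u$ and $v$ are within $d_N$-distance $26r$ of $A_r$.*

*Proof.* Start with $N=T$ and process the scales in increasing order. At scale $r$, call a pair $uv\in\mathcal H$ of this scale *open* if currently $d_N(u,v)>26r$. Let $A_r$ be a maximal set of endpoints of open pairs whose pairwise $d_N$-distances exceed $26r$. Then, for each $a\in A_r$, choose one open pair $aa'$ and add the edge $aa'$ to $N$.

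Property 2 follows from maximality, since distances in $N$ only decrease. We add length at most $r|A_r|$ at scale $r$, so it remains to bound $\sum_r r|A_r|$.

Split the scales $2^i$ into four classes according to $i \bmod 4$, and fix one class. View the edges of $N$ as real segments. We maintain a metric tree $B$ and a 1-Lipschitz map $\varphi:B\to N$. The invariant is that before a scale $r$ of our class is processed, every vertex of $T$ is within $d_N$-distance $r$ of $\varphi(B)$. Initially $B=T$ and $\varphi$ is the identity. Adding edges to $N$ preserves both the invariant and the Lipschitz property.

At scale $r$, choose for each $a\in A_r$ points $x_a,y_a\in B$ with $d_N(\varphi(x_a),a)\le r$ and $d_N(\varphi(y_a),a')\le r$. Here $d_N$ is measured before the new edges are added. As $\varphi$ is 1-Lipschitz, we get $d_B(x_a,y_a)>24r$, and $d_B(x_a,x_b)>24r$ for $a\neq b$. So Lemma 5.1 applies and gives a tree $B'$.

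After the edge $aa'$ is added, $N$ contains a walk of length at most $3r$ from $\varphi(x_a)$ to $\varphi(y_a)$. Map the new segment $x_ay_a$ onto this walk. This makes $\varphi$ a 1-Lipschitz map on $B'$. Every vertex of $T$ is now within $r+12r\le16r$ of $\varphi(B')$. The next scale of the class is at least $16r$, so the invariant holds with $B'$ in place of $B$.

The length of $B$ starts at $\ell(T)$, stays nonnegative, and drops by at least $r|A_r|/6$ at scale $r$. So each of the four classes contributes at most $6\,\ell(T)$ to the sum. ∎

## 6 Graded emulators

We now treat a single scale. We let an emulator consist of several grades, so that its long routes can be confined to a very small part of it.

**Definition 6.1.** Let $A\subseteq V$ and $r>0$. A *graded emulator* for $(A,r)$ with *profile* $(\lambda_i,\tau_i)_{0\le i\le h}$ consists of networks $H_0,\dots,H_h$ such that:

1. $\ell(H_i)\le\lambda_i\,r|A|$ for every $i$;
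2. any $a,b\in A$ with $d(a,b)\le r$ are joined by a walk in $\bigcup_iH_i$ that travels a distance of at most $\tau_i r$ in $H_i$, for every $i$.

We say that $G$ *admits* a profile if such an emulator, with its walks, can be computed in polynomial time for every $r$ and every $A$ with $|A|\le4k$.

### 6.1 General graphs

**Lemma 6.2.** *Every graph admits a one-grade profile with $\lambda_0=O(\sqrt{\log k})$ and $\tau_0=O(\log k/\log\log k)$.*

*Proof.* We use the greedy spanner of [ADD+93]. Let $g=\lceil2\log_2(4k)/\log_2\log_2(4k)\rceil$. Go through the pairs $a,b\in A$ with $d(a,b)\le r$. Add the edge $ab$ unless $a$ and $b$ are already joined by a path of at most $2g-1$ edges.

The resulting graph has no cycle with at most $2g$ edges. It therefore has at most $|A|(1+|A|^{1/g})\le|A|\big(1+\sqrt{\log_2(4k)}\big)$ edges [ADD+93]. Each edge has length at most $r$, so we can take $\tau_0=2g-1$. ∎

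### 6.2 Minor-free graphs and doubling metrics

In these classes a bipartite emulator with a constant number of portals per vertex suffices.

**Lemma 6.3.** *Graphs excluding a fixed minor, and graphs whose metric has fixed doubling dimension, admit a one-grade profile with $\lambda_0,\tau_0=O(1)$.*

*Proof.* For a fixed excluded minor we use sparse covers [KPR93, AGMW10]. There are constants $t$ and $\kappa$ such that, for every $r$, one can compute in polynomial time a family of vertex sets with three properties. Each set has $d$-diameter at most $tr$, each vertex lies in at most $\kappa$ sets, and each ball of radius $r$ lies in some set. Choose one portal in every set, and connect each $a\in A$ to the portals of its sets. This gives $\lambda_0=\kappa t$ and $\tau_0=2t$.

For doubling dimension $\delta$, take as portals a maximal subset of $A$ with pairwise distances greater than $r$. Connect each $a\in A$ to all portals within distance $2r$. There are at most $4^\delta$ of them. If $d(a,b)\le r$, then the portal nearest to $a$ is within $r$ of $a$ and within $2r$ of $b$. This gives $\lambda_0=2\cdot4^\delta$ and $\tau_0=3$. ∎

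### 6.3 A hierarchy of portals

**Lemma 6.4.** *Every graph admits a profile with $h=O(\log\log (4k))$ and*
$$\tau_i=8\cdot5^i,\qquad\lambda_i=8\cdot5^i\cdot2^{-(3/2)^i}.$$

*Proof.* Let $A^0=A$, $\rho_i=5^ir$ and $D_i=2^{(3/2)^i}$. For $a\in A^i$, the *ball* of $a$ is the set of vertices of $A^i$ within distance $\rho_i$ of $a$. Call $a$ *dense* if its ball has at least $D_i$ vertices.

Let $A^{i+1}$ be a maximal set of dense vertices with pairwise disjoint balls. Every dense vertex is within $2\rho_i$ of a vertex of $A^{i+1}$, which we call its portal. The network $H_i$ connects each dense vertex to its portal, and each other vertex of $A^i$ to its whole ball.

We have $|A^{i+1}|\le|A^i|/D_i$, so $|A^i|\le|A|\cdot2^{2-2(3/2)^i}$. Hence the sets become empty after $O(\log\log(4k))$ steps. Since $D_i\ge2$,
$$\ell(H_i)\le D_i\,\rho_i\,|A^i|\le4\cdot5^i\cdot2^{-(3/2)^i}\,r|A|.$$

Now let $a,b\in A^i$ with $d(a,b)\le\rho_i$. If one of them is not dense, then $a=b$ or $H_i$ contains the edge $ab$. Otherwise we move both to their portals, travelling at most $4\rho_i$ in $H_i$. The portals lie in $A^{i+1}$ and are within $5\rho_i=\rho_{i+1}$ of each other, so we continue with them. Starting from $i=0$, this gives the required walk. ∎

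## 7 Approximation algorithms

### 7.1 The generic theorem

For a cost function $f$ and $\lambda,\tau>0$, define
$$\gamma_f(\lambda,\tau)=\sup_{y\ge w_{\min}}\frac{\lambda\,f(\tau y/\lambda)}{f(y)}.$$
If $\tau\le\lambda$, monotonicity bounds this by $\lambda$. If $\tau\ge\lambda$, concavity bounds it by $\tau$. Thus
$$\gamma_f(\lambda,\tau)\le\max(\lambda,\tau).\tag{5}$$

**Theorem 7.1.** *Suppose that $G$ admits a profile $(\lambda_i,\tau_i)_{0\le i\le h}$. Then we can compute in polynomial time a routing $x$ such that every cost function $f$ satisfies*
$$\mathrm{cost}_f(x)\le C\Big(1+\sum_{i=0}^h\gamma_f(\lambda_i,\tau_i)\Big)\mathrm{OPT}_f,$$
*where $C$ is an absolute constant.*

*Proof.* Compute the layers and hops of Section 4. For every layer $j<m$ and every color of $Z_j$, apply Lemma 5.2 to a spanning tree of the color and to the hops of layer $j$ in that color. A layer has at most $2k$ hops, so each set $A_r$ has at most $4k$ vertices. For each nonempty $A_r$, compute a graded emulator for $(A_r,53r)$.

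Consider a hop $uv$ of scale $r$. If its ends are within $26r$ in the skeleton, route it there. Otherwise, walk in the skeleton from $u$ to some $a\in A_r$ and from some $b\in A_r$ to $v$, at most $26r$ each. Then $d(a,b)\le53r$, and we join $a$ to $b$ in the emulator.

For each demand, concatenate the walks of its hops and expand their edges into paths of $G$. Remove cycles to get a simple path $P_q$. These paths form the routing $x$.

*Accounting by layer and grade.* Treat the skeletons as an additional grade $i=-1$, with $\lambda_{-1}=\tau_{-1}=1$. Let $N_{j,i}$ be the disjoint union of all networks of grade $i$ built for layer $j$. By (2) and Lemma 5.2,
$$\ell(N_{j,i})=O(\lambda_iW_j).\tag{6}$$
A hop $uv$ of layer $j$ and scale $r$ travels at most $53\tau_ir\le106\,\tau_i\,d(u,v)$ in $N_{j,i}$. Let $\Lambda_{j,i}$ be the total distance that the demands travel in $N_{j,i}$, weighted by $w_q$. By Lemma 4.3,
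$$\Lambda_{j,i}=O(\tau_iR_{j+1}).\tag{7}$$

*Rent-or-buy functions.* Fix $M>0$. For each grade $i$, let $j_i\in\{0,\dots,m\}$ minimize $M\lambda_iW_j+\tau_iR_j$ over $j$. Let $I\subseteq E$ contain the edges of $G$ that underlie the networks $N_{j,i}$ with $j\ge j_i$, over all grades $i$. Bound $\min(M,x_e)$ by $M$ for $e\in I$ and by $x_e$ for $e\notin I$. Then
$$
\begin{aligned}
\sum_ec_e\min(M,x_e)&\le M\,c(I)+\sum_qw_q\,c(P_q\setminus I)\\
&\le\sum_i\Big(M\sum_{j\ge j_i}\ell(N_{j,i})+\sum_{j<j_i}\Lambda_{j,i}\Big)\\
&\le O(1)\sum_i\big(M\lambda_iW_{j_i}+\tau_iR_{j_i}\big)\\
&\le O(1)\sum_i\mathrm{RB}(M\lambda_i,\tau_i).
\end{aligned}
$$
The third line uses (6), (7) and property 2 of Lemma 4.1. The last line uses property 3 of that lemma. By (1), every routing $x^*$ therefore satisfies
$$\sum_ec_e\min(M,x_e)\le O(1)\sum_i\lambda_i\sum_ec_e\min\big(M,\ \tau_ix^*_e/\lambda_i\big).\tag{8}$$

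*General functions.* Let $x^*$ be optimal for $f$. Apply Lemma 2.2 to the set of all positive numbers among the $x_e$ and the $\tau_ix_e^*/\lambda_i$. Multiply (8) by $a_M$ and sum over $M$. This yields
$$\mathrm{cost}_f(x)\le O(1)\sum_i\sum_ec_e\,\lambda_if(\tau_ix_e^*/\lambda_i).$$
Each $x^*_e$ is zero or at least $w_{\min}$. So grade $i$ contributes at most $\gamma_f(\lambda_i,\tau_i)\,\mathrm{OPT}_f$ to the sum. The grade $i=-1$ contributes $\mathrm{OPT}_f$. ∎

### 7.2 Applying the emulators

**Theorem 7.2.** *For every instance with $k\ge3$ demands we can compute in polynomial time a routing $x$ with $\mathrm{cost}_f(x)=O(\log k/\log\log k)\cdot\mathrm{OPT}_f$ for all cost functions $f$.*

*Proof.* Combine Theorem 7.1 with Lemma 6.2 and (5). ∎

**Theorem 7.3.** *If $G$ excludes a fixed minor, or its metric has fixed doubling dimension, we can compute in polynomial time a routing $x$ with $\mathrm{cost}_f(x)=O(1)\cdot\mathrm{OPT}_f$ for all cost functions $f$.*

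*Proof.* Combine Theorem 7.1 with Lemma 6.3 and (5). ∎

**Theorem 7.4.** *For every instance we can compute in polynomial time a routing $x$ with $\mathrm{cost}_f(x)=O((1-p)^{-4})\cdot\mathrm{OPT}_f$ for all $p\in[0,1)$ and all $p$-economical cost functions $f$.*

*Proof.* Use the profile of Lemma 6.4. Put $\varepsilon=1-p$ and $z_i=\varepsilon(3/2)^i$. Since $\tau_i\ge\lambda_i$ and $5\le(3/2)^4$,
$$\gamma_f(\lambda_i,\tau_i)\le\lambda_i(\tau_i/\lambda_i)^p=8\cdot5^i\,2^{-z_i}\le8\,\varepsilon^{-4}z_i^4\,2^{-z_i}.$$
The numbers $z_i$ form a geometric sequence with ratio $3/2$. Hence $\sum_iz_i^4\,2^{-z_i}$ is bounded by an absolute constant, and Theorem 7.1 gives the claim. ∎

### 7.3 A matching lower bound for simultaneous routings

The usual girth obstruction for spanners [ADD+93] shows that Theorem 7.2 is optimal, whatever the running time.

**Theorem 7.5.** *For infinitely many $k$ there is an instance with $k$ demands in which every routing costs $\Omega(\log k/\log\log k)\cdot\mathrm{OPT}_f$ for $f(y)=y$ or for $f(y)=\min(y,1)$.*

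*Proof.* For every $g\ge3$ there is a connected $g$-regular graph of girth at least $g$ with $n\le4g^g$ vertices [ES63]. Give each edge length 1, and place a unit demand between its ends. Then $k=gn/2$, so $g=\Omega(\log k/\log\log k)$.

Suppose that a routing uses at least $k/2$ edges. For $\min(y,1)$ it pays at least $gn/4$, while routing on a spanning tree pays at most $n-1$.

Otherwise, at least $k/2$ demands avoid their own edge, and each of them travels at least $g-1$. For $f(y)=y$ the routing pays at least $k(g-1)/2$, while the optimum is $k$. In both cases the ratio is at least $g/4$. ∎

## 8 Conclusions

We have shown that uniform buy-at-bulk with many commodities has a sublogarithmic approximation, and we have determined its best simultaneous ratio. The ratio is constant if either the graph or the cost function is suitably restricted. Several questions remain.

1. What is the best ratio for a single given function? Theorem 7.5 does not limit algorithms that read $f$. The gap between $\log^{1/4-\varepsilon}$ and $\log k/\log\log k$ remains open, even for one cable type.
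2. Can the bound of Theorem 7.4 be lowered to $O(1/(1-p))$?
3. Can the layers be maintained with few changes as demands arrive? For Steiner forest, a constant ratio with logarithmic amortized recourse is known [LMST26].
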